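# Which common noises restore uniqueness in mean field games? A sharp bracket criterion and the Krylov–Safonov theorem on Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the common noises that make finite-dimensional mean field game master equations globally well posed without any monotonicity. For periodic noise vector fields with no common zero, this happens if and only if the fields and their *first* Lie brackets span the state space at every point. Hörmander's condition is not enough, and about $\sqrt d$ Brownian motions are necessary and sufficient for $d$ state variables. The sufficiency is a scale-critical problem. To solve it we prove the Krylov–Safonov Harnack inequality and Hölder estimate for nondivergence equations on every Carnot group, with no continuity or Cordes–Landis condition on the coefficients.

## 1. Introduction

### 1.1 The problem

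Let $V_1,\dots,V_m\in C_b^\infty(\mathbb R^n;\mathbb R^n)$ be the vector fields of the common noise, viewed as derivations. With time reversed, the master equation for $U:[0,T]\times\mathbb R^n\to\mathbb R^k$ is

$$\partial_tU+F(t,z,U)\cdot\nabla U=\tfrac12\sum_iV_i^2U+\sum_i\Theta_i(t,z)V_iU+G(t,z,U),\qquad U(0,\cdot)=U_0.\tag{M}$$

We call the data *admissible* if:

- $U_0$ and the matrices $\Theta_i$ are in $C_b^\infty$;
- $F$ and $G$ are in $C_b^\infty$ on each set $\{|u|\le R\}$;
- $u\cdot G(t,z,u)\le C(1+|u|^2)$.

A *Lipschitz solution* is a bounded continuous distributional solution that is Lipschitz in $z$, uniformly in $t$. An *equilibrium* from $z_0$ is a solution, on some filtered probability space with a Brownian motion $W$, of

$$\begin{aligned}dZ_t&=-F(T-t,Z_t,Y_t)\,dt+\textstyle\sum_iV_i(Z_t)\circ dW^i_t,&Z_0&=z_0,\\ dY_t&=-\big(G(T-t,Z_t,Y_t)+\textstyle\sum_i\Theta_i(T-t,Z_t)K^i_t\big)dt+\sum_iK^i_tdW^i_t+dM_t,&Y_T&=U_0(Z_T).\end{aligned}\tag{E}$$

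Here $Y$ is bounded, $K$ is square integrable, and $M$ is a square integrable martingale orthogonal to $W$.

Bertucci and Meynard [BM] study the case $z=(x,p)$, where $x$ describes the population and the noise drives an additional variable $p$. They obtain global Lipschitz solutions under monotonicity conditions. We ask which noises make such conditions unnecessary.

### 1.2 Previous results

Without monotonicity, (M) and (E) are well posed when the $V_i$ themselves span $\mathbb R^n$ uniformly (Ma–Protter–Yong [MPY], Delarue [D1]). The restoration of uniqueness theorems for mean field games likewise use noise that acts directly in every direction in which the players move the population. See [F] for linear-quadratic games, [BCCD] for finite state games and [D2] for infinite-dimensional noise. The singular drifts on the Heisenberg group in [HW] also lie in the range of the noise. In the other direction, viscosity transverse to the transport does not prevent shocks [CGM].

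The Krylov–Safonov theorem [KS] on Carnot groups is a long-standing problem, already for the Heisenberg group; see [G]. It is known on groups of Heisenberg type under a Cordes–Landis restriction on the ellipticity [GT, T], and under continuity assumptions [AGT]. The kinetic analogue was proved in 2026; see Hao–Zhang [HZ], and the exposition by Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu [L+] of a proof found by GPT-6 Astra. I know of no paper treating general coefficients on a nonabelian Carnot group. ([L+] points to online material on further Aleksandrov-type estimates, which I have not seen.)

### 1.3 Results

Put $\mathcal V(z)=\operatorname{span}\{V_i(z),[V_i,V_j](z)\}$.

**Theorem A.** *Suppose that for some $c>0$*

$$\sum_i(V_i(z)\cdot\xi)^2+\sum_{i<j}([V_i,V_j](z)\cdot\xi)^2\ge c|\xi|^2\qquad(z,\xi\in\mathbb R^n).\tag{H}$$

*Then for every $T$ and all admissible data, (M) has a unique Lipschitz solution, and it lies in $C_b^\infty$. From every $z_0$ there is a pathwise unique equilibrium. It is adapted to $W$ and satisfies $Y_t=U(T-t,Z_t)$.*

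For the converse, fix $1\le d\le n$, write $z=(x,p)\in\mathbb R^d\times\mathbb R^{n-d}$, and let $\Pi$ be the projection onto $\mathbb R^d\times\{0\}$. Given a drift $b\in C_b^\infty$ and a function $f(t,z)$, put $\tilde b=-b+\frac12\sum(\mathrm DV_i)V_i$ and take

$$k=n,\quad F=b+\Pi u,\quad\Theta_i=(\mathrm DV_i)^\top,\quad G=(\mathrm D\tilde b)^\top u+\nabla f,\quad U_0=0.\tag{1.1}$$

Then (E) is the Pontryagin system of a potential game in which $Z$ is the conditional mean of the players' states. Each player minimizes $\mathbb E\int_0^T(\frac12|\alpha_t|^2+\nabla f(T-t,Z_t)\cdot\xi_t)\,dt$ subject to

$$d\xi=\big(\Pi\alpha+\tilde b(Z)+\mathrm D\tilde b(Z)(\xi-Z)\big)dt+\textstyle\sum_i\big(V_i(Z)+\mathrm DV_i(Z)(\xi-Z)\big)dW^i.$$

**Theorem B.** *Suppose that at one point $z_0$ we have $\mathbb R^d\times\{0\}\not\subset\mathcal V(z_0)$ and some $V_i(z_0)\ne0$. Then for every $b$ and $T>0$ there is $f\in C_c^\infty([0,T]\times\mathbb R^n)$ such that, for the data (1.1), equation (M) has no Lipschitz solution on $[0,T]$, and there are two equilibria from $z_0$ whose processes $Z$ have different laws.*

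Taking $d=n$ gives the characterization.

**Corollary C.** *Let the $V_i$ be periodic with no common zero. The following are equivalent.*

1. *$\mathcal V(z)=\mathbb R^n$ for every $z$.*
2. *(M) has a Lipschitz solution for all horizons and admissible data.*
3. *The equilibrium law of $Z$ is unique for all horizons, admissible data and starting points.*

For example, $(\partial_p,\ \sin p\,\partial_x)$ restores uniqueness. The pair $(\partial_p,\ \sin^2p\,\partial_x)$ does not, although it satisfies Hörmander's condition.

For noise through an additional variable $p\in\mathbb R^m$, take $V_i=\partial_{p_i}+\Sigma_i(x,p)\cdot\nabla_x$. The case $\Sigma=0$ is the basic model of [BM]. The criterion says that the brackets $[V_i,V_j]$ span $\mathbb R^d$, which forces $m(m-1)/2\ge d$. Conversely $m=3\lceil\sqrt d\,\rceil$ suffices: label the coordinates of $x$ by pairs $(i,j)$ with $i,j\le\lceil\sqrt d\,\rceil$, and let $x_{ij}$ receive the noise $\sin p_i^1\,dp_j^2+\cos p_i^1\,dp_j^3$.

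In time $t$ the players displace the state by order $t$, and so do the Lévy areas of the noise. Thus (H) is a critical case, like the critical fractional Burgers equation [KNS]. A bounded drift along $[V_i,V_j]$ is an antisymmetric part of the leading coefficients. This leads to the next theorem.

Let $\mathbb G$ be a Carnot group of any step, with left-invariant horizontal fields $X_1,\dots,X_m$, Carnot–Carathéodory distance $d_{\mathbb G}$ and balls $B_r(g)$. Put

$$\mathcal A=\{a\in\mathbb R^{m\times m}:a\xi\cdot\xi\ge\lambda|\xi|^2,\ |a|\le\Lambda\},\qquad L_a=\partial_t-\sum a_{ij}X_iX_j .$$

Here $\lambda>0$, and **$a$ need not be symmetric**. A continuous $u$ is a *supersolution* if, whenever $\varphi\in C^2$ and $u-\varphi$ has a local minimum at $x$, some $a\in\mathcal A$ satisfies $L_a\varphi(x)\ge0$. It is a *solution* if $u$ and $-u$ are supersolutions. This includes all $C^2$ solutions of $L_{a(t,g)}u=0$ with arbitrary $\mathcal A$-valued coefficients.

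**Theorem D.** *Let $\mathcal O=(-4,0)\times B_8$, $Q^-=(-3,-2)\times B_1$ and $Q^+=(-1,0)\times B_1$. There are $C,\alpha_0>0$, depending only on $\mathbb G,\lambda,\Lambda$, such that every solution $u$ in $\mathcal O$ satisfies*

$$\sup_{Q^-}u\le C\inf_{Q^+}u\quad\text{if }u\ge0,\qquad\qquad\operatorname*{osc}_{(-r^2,0)\times B_r}u\le Cr^{\alpha_0}\operatorname*{osc}_{\mathcal O}u\quad(0<r\le1).$$

The elliptic theorem is the time-independent case.

The main new step is the entropy estimate of Section 2. Controlling entropy growth by the variation of an averaged coefficient is also the idea of [HZ, L+]. Those proofs use a Gaussian smoothing that preserves the form of the equation. Here the smoothing does not commute with $L_a$, and we never derive an equation for the smoothed measure. We freeze the coefficients at each scale instead, in a quantitative form of the blow-up arguments of [DR, DMMPR].

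We do not treat state spaces with boundary or of infinite dimension.

## 2. An entropy estimate

In Sections 2 and 3, constants depend only on $\mathbb G,\lambda,\Lambda$ unless indicated. Let $\mathbb S=\mathbb R\times\mathbb G$, in exponential coordinates, with identity $o$ and dilations $\delta_r(t,g)=(r^2t,\delta_rg)$. We use the left-invariant metric $\max(|t-t'|^{1/2},d_{\mathbb G}(g,g'))$, with balls $\mathbf B_r(x)$ and $\mathbf B_r=\mathbf B_r(o)$. Haar measure is bi-invariant, and we normalize it so that $|\mathbf B_r|=r^D$.

**Proposition 1.** *Let $\mu$ be a compactly supported probability measure on $\mathbb S$ and let $a:\mathbb S\to\mathcal A$ be Borel. Suppose*

$$\Big|\int L_{a(x)}\varphi(x)\,d\mu(x)\Big|\le K\|\varphi\|_\infty\qquad(\varphi\in C_c^\infty).$$

*Then $\mu$ has a density, and $\int\mu\log\mu\le C(1+K)$.*

By the Riesz theorem, $\int L_a\varphi\,d\mu=\int\varphi\,d\sigma$ for a signed measure $\sigma$ with $|\sigma|(\mathbb S)\le K$.

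### 2.1 Constant coefficients

For constant $c\in\mathcal A$ we have $L_c=X_0^c-\sum_{i\ge1}(X_i^c)^2$, where

$$X_0^c=\partial_t-\tfrac12\textstyle\sum c^{\rm skew}_{ij}[X_i,X_j],\qquad X_i^c=\sum_j(\sqrt{c^{\rm sym}})_{ij}X_j .$$

These fields generate the Lie algebra of $\mathbb S$. By Hörmander's theorem [H], distributional solutions of $L_ch=0$ in an open set $\Omega$ are smooth. The closed graph theorem then gives $\|h\|_{C^j(\Omega')}\le C_{j,\Omega',\Omega}\|h\|_{L^1(\Omega)}$ for $\Omega'\Subset\Omega$.

This constant is uniform in $c$. Indeed, let $\mathbb F$ be the free nilpotent group on $m+1$ generators with the same step as $\mathbb G$, and let $\pi_c:\mathbb F\to\mathbb S$ send the generators to $X_0^c,\dots,X_m^c$. In exponential coordinates the $\pi_c$ form a compact family of surjective linear maps. The functions $h(x\pi_c(\cdot))$ all solve one fixed Hörmander equation near the identity of $\mathbb F$, and we apply the estimate there.

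Let $\gamma_s$ be the diffusion on $\mathbb G$ with generator $\sum c_{ij}X_iX_j$, started at the identity. By Duhamel's formula, $\mathcal K_c=\int_0^\infty\operatorname{Law}(s,\gamma_s^{-1})\,ds$ is a fundamental solution of $L_c$. It has no atom at $o$, and $\mathcal K_c(\mathbf B_R)\le R^2$. It is therefore a locally integrable function, smooth off $o$, with bounds uniform in $c$. For $\psi\in C_c^\infty(\mathbf B_1)$, the function

$$\varphi(x)=\int\psi(y)\mathcal K_c(y^{-1}x)\,dy=\int\psi(xy^{-1})\mathcal K_c(y)\,dy\tag{2.1}$$

satisfies $L_c\varphi=\psi$ and $\|\varphi\|_{C^3(\mathbf B_1)}\le C\|\psi\|_{C^3}$.

### 2.2 Decay of the excess

For a signed Radon measure $\nu$ put

$$\|\nu\|_{x,r}=\sup\Big\{r^{-D}\Big|\int\psi(\delta_{1/r}(x^{-1}y))\,d\nu(y)\Big|:\psi\in C_c^\infty(\mathbf B_1),\ \|\psi\|_{C^3}\le1\Big\}.$$

We identify $\tau\in\mathbb R$ with $\tau$ times Haar measure. Then $\|\tau\|_{x,r}$ is independent of $(x,r)$ and at most $|\tau|$. Define

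$$N(x,r)=\|\mu\|_{x,r},\qquad A(x,r)=\min_\tau\|\mu-\tau\|_{x,r},\qquad E=A^2/N,$$

with $0/0=0$. Note that $E\le A\le N$ and $\mu(\mathbf B_{r/2}(x))\le Cr^DN(x,r)$. Finally let

$$\beta(x,r,c)=r^{-D}\sup_\psi\Big|\int\psi\,(a-c)\,d\mu\Big|,$$

where $\psi$ ranges over the $r^{-1}$-Lipschitz functions supported in $\mathbf B_{r/32}(x)$ with $|\psi|\le1$.

**Lemma 2.** *There is $\theta\in(0,1/128)$ such that, for all $x$, $r$ and $c\in\mathcal A$,*

$$E(x,\theta r)\le\tfrac12E(x,r)+C\,\frac{\beta(x,r,c)^2}{N(x,r)}+Cr^{2-D}|\sigma|(\mathbf B_r(x)).$$

*Proof.* The total mass of $\mu$ plays no role here, so by scaling we take $x=o$ and $r=1$. Unprimed quantities refer to radius $1$ and primed ones to radius $\theta$. We may assume $N,N'>0$. Constants $C$ do not depend on $\theta$.

Choose $\tau$ so that $\nu=\mu-\tau$ has $\|\nu\|_{o,1}=A$. Fix $\chi\in C_c^\infty(\mathbf B_{1/32})$ equal to $1$ on $\mathbf B_{1/64}$. Let $\psi=\theta^{-D}\psi_0\circ\delta_{1/\theta}$ be a test function for $\|\cdot\|_{o,\theta}$, so that $\int|\psi|\le1$. Define $\varphi$ by (2.1). Then $\psi=L_c(\chi\varphi)-[L_c,\chi]\varphi$, and $L_c(\chi\varphi)$ has zero Haar integral. Hence

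$$\int\psi\,d\nu=\int\chi\varphi\,d\sigma+\sum_{i,j}\int(a-c)_{ij}X_iX_j(\chi\varphi)\,d\mu+\int\psi(y)h(y)\,dy,\tag{2.2}$$

where $h(y)=-\int[L_c,\chi]\mathcal K_c(y^{-1}\cdot)\,d\nu$.

For $y\in\mathbf B_{1/128}$, the coefficients of the commutator are supported at distance at least $1/128$ from $y$. So the integrand defining $h$ is smooth in both variables, with uniform bounds. This gives $|h|\le CA$ and $|h-h(o)|\le C\theta A$ on $\mathbf B_\theta$.

Since $\|\chi\varphi\|_{C^3}\le C_\theta$, the second term in (2.2) is at most $C_\theta\beta$ in absolute value. The first is at most $C_\theta|\sigma|(\mathbf B_1)$. It also equals $\int L_a(\chi\varphi)\,d\mu$, so it is at most $C_\theta N$. With $\epsilon=C_\theta\big(\beta+\sqrt{N|\sigma|(\mathbf B_1)}\big)$ we obtain

$$A'\le C\theta A+\epsilon,\qquad\|\nu\|_{o,\theta}\le CA+\epsilon.$$

The second bound gives $N\le A+\|\tau\|_{o,\theta}\le N'+CA+\epsilon$. Using $A'\le N'$,

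$$NE'=\frac{A'^2N}{N'}\le A'(A'+CA+\epsilon)\le C\theta A^2+C\epsilon^2/\theta.$$

Divide by $N$ and take $\theta$ small. ∎

### 2.3 Proof of Proposition 1

**Step 1: a smoothing chain.** Fix $\theta$ from Lemma 2. Fix a probability density $\eta\in C_c^\infty(\mathbf B_{1/8})$ that is positive on the closure of $\mathbf B_{1/16}$. Take independent variables $Z\sim\mu$ and $\xi_k$, $k\ge0$, where $\xi_k$ has density $\eta_k=\theta^{-kD}\eta\circ\delta_{\theta^{-k}}$. Put

$$Z_k=Z\,(\cdots\xi_{k+2}\xi_{k+1}\xi_k).$$

The infinite product converges, and $Z_k=Z_{k+1}\xi_k$. The point $Z_k$ is within $\theta^k/4$ of $Z$ and of every later $Z_j$. The product in parentheses has density $\theta^{-kD}\phi\circ\delta_{\theta^{-k}}$ for one fixed $\phi\in C_c^\infty(\mathbf B_{1/4})$.

Let $\mu_k$ be the density of $Z_k$, and let $r=\theta^k$. Testing $\mu-\tau$ against these kernels gives, for every $\tau$,

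$$|\mu_k(x)-\tau|+\sup_{\mathbf B_{r/8}(x)}|\mu_{k+1}-\tau|\le C\|\mu-\tau\|_{x,r}.$$

Taking first $\tau=0$ and then the optimal $\tau$, we get at $(x,r)$

$$\mu_k(x)\le CN,\qquad N\le C(A+\mu_k(x)),\qquad\sup_{\mathbf B_{r/8}(x)}|\mu_{k+1}-\mu_k(x)|\le CA.\tag{2.3}$$

**Step 2: the coefficients vary at few scales.** Let $\mathcal F_k=\sigma(Z_0,\dots,Z_k)$ and $M_k=\mathbb E[a(Z)|\mathcal F_k]$. This is a bounded martingale. Since $\xi_0,\dots,\xi_{k-1}$ are independent of $(Z,Z_k)$, we have $M_k=a_k(Z_k)$ for a Borel function $a_k$. By convexity, $a_k$ can be taken $\mathcal A$-valued.

Let $\psi$ be a test function for $\beta_k(x):=\beta(x,r,a_k(x))$. Write $\psi(Z)=\sum_{j>k}\Delta_j$, where $\Delta_{k+1}=\psi(Z_{k+1})$ and $\Delta_j=\psi(Z_j)-\psi(Z_{j-1})$ for larger $j$. Each $\Delta_j$ is $\mathcal F_j$-measurable, is bounded by $\theta^{j-k-1}$, and vanishes unless $Z_{k+1}\in\mathbf B_{r/16}(x)$. On that event $r^{-D}\le C\eta_k(Z_{k+1}^{-1}x)$. Therefore

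$$\beta_k(x)\le C\sum_{j>k}\theta^{j-k}\,\mathbb E\big[\eta_k(Z_{k+1}^{-1}x)\,|M_j-a_k(x)|\big].$$

Apply Cauchy–Schwarz, use $\mathbb E\,\eta_k(Z_{k+1}^{-1}x)=\mu_k(x)\le CN(x,r)$, and integrate in $x$. Since $\xi_k$ is independent of $(Z_{k+1},M_j)$, we get

$$\int\frac{\beta_k(x)^2}{N(x,\theta^k)}\,dx\le C\sum_{l\ge1}\theta^l\,\mathbb E|M_{k+l}-M_k|^2.$$

Martingale increments are orthogonal, so the right sides sum over $k$ to at most $C\Lambda^2\sum_ll\theta^l$.

Put $e_k=\int E(x,\theta^k)\,dx$. Then $e_k\le\int N(x,\theta^k)\,dx\le1$. Integrate Lemma 2 with $c=a_k(x)$; its last term contributes at most $C\theta^{2k}K$. Summing over $k$ gives

$$\sum_ke_k\le C(1+K).\tag{2.4}$$

**Step 3: the excess controls entropy.** Let $H_k=\int\mu_k\log\mu_k$. Since $\mu_k(x)=\int\eta_k(y^{-1}x)\mu_{k+1}(y)\,dy$,

$$H_{k+1}-H_k=\int I(x)\,dx,\qquad I(x)=\int\eta_k(y^{-1}x)\,\mu_{k+1}(y)\log\frac{\mu_{k+1}(y)}{\mu_k(x)}\,dy.$$

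Here $I(x)=0$ if $\mu_k(x)=0$. Otherwise $\log s\le s-1$ gives

$$I(x)\le\int\eta_k(y^{-1}x)\,\mu_{k+1}\frac{\mu_{k+1}-\mu_k(x)}{\mu_k(x)}\,dy=\int\eta_k(y^{-1}x)\frac{(\mu_{k+1}-\mu_k(x))^2}{\mu_k(x)}\,dy.$$

By (2.3), the first form is at most $CA$ and the second is at most $CA^2/\mu_k(x)$. Using (2.3) again, $IN\le CA^2$, that is, $I\le CE$. Since $H_0\le C$, (2.4) yields $\sup_kH_k\le C(1+K)$.

The $\mu_k$ have supports in a fixed compact set and converge weakly to $\mu$. Lower semicontinuity of entropy finishes the proof. ∎

## 3. Proof of Theorem D

**Lemma 3.** *There is $\delta_0\in(0,1)$ with the following property. If $u\ge0$ is a supersolution in $\mathbf B_r(x)$ and $|\{u>l\}\cap\mathbf B_r(x)|\ge(1-\delta_0)r^D$, then $u\ge l/2$ on $\mathbf B_{r/2}(x)$.*

*Proof.* Take $x=o$ and $r=l=1$. Fix $\zeta\in C_c^\infty(\mathbf B_1;[0,1])$ equal to $1$ on $\mathbf B_{1/2}$, and put $K=4\sup_{a\in\mathcal A}\|L_a\zeta\|_\infty$. The compact set $S=\{u\le1\}\cap\operatorname{supp}\zeta$ has $|S|\le\delta_0$. We claim that, if $\delta_0$ is small, some $\varphi\in C_c^\infty$ with $|\varphi|\le1$ satisfies $L_a\varphi>K$ on $S$ for all $a\in\mathcal A$.

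Suppose not. In $C(S\times\mathcal A)$, the convex set of functions $(x,a)\mapsto L_a\varphi(x)$ with $|\varphi|\le1$ then misses the open convex set $\{f>K\}$. By Hahn–Banach there is a probability measure on $S\times\mathcal A$ under which all these functions have mean at most $K$. Let $\mu$ be its first marginal and $a(x)$ the conditional mean of the second coordinate. Proposition 1 and Jensen's inequality give

$$\log(1/|S|)\le\int\mu\log\mu\le C(1+K).$$

This is false for small $\delta_0$, which proves the claim.

Let $\Psi=\zeta-(1+\varphi)/4\le\zeta$. If $u-\Psi$ were negative somewhere, it would attain its minimum at a point of $S$. There $L_a\Psi<0$ for all $a$, a contradiction. Hence $u\ge\Psi\ge1/2$ on $\mathbf B_{1/2}$. ∎

**Lemma 4.** *For $R\ge1$ and $0<\tau_1\le\tau_2$ there is $c>0$ with the following property. If $u\ge0$ is a supersolution near $[t_0,t_1]\times\overline B_{(R+1)r}(g)$ and $\tau_1\le(t_1-t_0)/r^2\le\tau_2$, then*

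$$\inf_{B_{Rr}(g)}u(t_1,\cdot)\ge c\inf_{B_r(g)}u(t_0,\cdot).$$

*Proof.* Normalize so that $r=1$, $t_0=0$, $g$ is the identity, and $u(0,\cdot)\ge1$ on $B_1$. Fix $w_0\in C_c^\infty(B_1;[0,1])$ equal to $1$ at the identity. Join the identity to $g_1\in B_R$ by a piecewise smooth horizontal path $\gamma:[0,t_1]\to B_R$ of speed at most $R/t_1$.

The function $w(t,g)=w_0(g\gamma(t)^{-1})$ is supported in $B_{R+1}$. It satisfies $|\partial_tw|\le R|Xw|/t_1$ and $|\sum a_{ij}X_iX_jw|\le K$, with $K=K(R)$. Put $\rho=(w-Kt)_+$ and $\varphi=e^{-Mt}\rho^3$. For $M=R^2/(\lambda t_1^2)$ and all $a\in\mathcal A$,

$$L_a\varphi\le e^{-Mt}\rho\,\big(-M\rho^2+3R\rho|Xw|/t_1-6\lambda|Xw|^2\big)\le0.$$

On each successive interval $[t',t'']$ where $\gamma$ is smooth, $u-\varphi+\epsilon/(t''-t)$ cannot have a negative minimum. Hence $u\ge\varphi$. If $t_1\le1/(2K)$, this gives $u(t_1,g_1)\ge\frac18e^{-R^2/(\lambda t_1)}$. For larger $t_1$, subdivide the time interval and iterate. ∎

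The rest is the covering argument of Krylov and Safonov. Let $Q^*=(-\frac72,-\frac32)\times B_2$.

**Lemma 5.** *There is $\epsilon_0>0$ such that every supersolution $u\ge0$ in $\mathcal O$ satisfies*

$$|\{u>l\}\cap Q^*|\le C\big(l^{-1}\inf_{Q^+}u\big)^{\epsilon_0}\qquad(l>0).$$

*Proof.* By homogeneity it suffices to prove the bound $Cl^{-\epsilon_0}$ when $\inf_{Q^+}u\le1$. Call a ball $\mathbf B_r(t,g)$ *$l$-dense* if it satisfies the hypothesis of Lemma 3, has $r\le\frac14$, and has its center in $Q^{**}=(-\frac{15}4,-\frac54)\times B_3$.

*Dense balls are small.* For such a ball, $u(t,\cdot)\ge l/2$ on $B_{r/2}(g)$. Apply Lemma 4 repeatedly with $R=2$ and $\tau_1=\tau_2=1$, until the radius first reaches at least $\frac18$. This takes time at most $\frac1{48}$. One more application, with radius $\frac18$ and $R=32$, gives $u\ge c\,r^\gamma l$ on $Q^+$ for some $\gamma>0$. Hence $r\le C_1l^{-1/\gamma}$.

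*Stacks.* Fix $n_0$ with $q:=(1-5^{-D}\delta_0)(1+1/n_0)<1$. By Lemma 4 there is $M>1$ such that, for each sufficiently small $l$-dense ball, $u>l/M$ on its *stack*

$$(t+r^2,\ t+(2n_0+1)r^2)\times B_r(g).$$

Let $\Omega_k$ be the open neighborhood of $Q^*$ of radius $\sqrt{2n_0+1}\,C_1\sum_{j>k}M^{-j/\gamma}$. Take $k\ge k_0$, where $k_0$ makes this radius less than $\frac14$, so that $\Omega_k\subset Q^{**}$. Put $S_k=\{u>M^k\}\cap\Omega_k$.

*Covering.* For $x\in S_{k+1}$, the density of $S_{k+1}$ in $\mathbf B_r(x)$ is $1$ for small $r$ and less than $1-\delta_0$ for $r=\frac14$. Choose $r_x<\frac14$ at which it equals $1-\delta_0$. This ball is $M^{k+1}$-dense, so its stack lies in $S_k$.

Let $J$ be the union of these balls and $J^+$ the union of their stacks. Vitali's lemma gives a disjoint subfamily of total measure at least $5^{-D}|J|$. Thus $|S_{k+1}|\le(1-5^{-D}\delta_0)|J|$.

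Fix $g$, and let $(s,s')$ be a component of the section of $J^+$ over $g$. Every ball whose stack contributes to this component has its time interval inside $(s-(s'-s)/n_0,\ s')$. By Fubini, $|J|\le(1+1/n_0)|J^+|$. Altogether $|S_{k+1}|\le q|S_k|$, which proves the lemma. ∎

**The Harnack inequality.** Let $u\ge0$ be a solution with $\inf_{Q^+}u\le1$. Let $x\in Q^*$, $l=u(x)>0$ and $r=C_2l^{-\epsilon_0/D}$, and suppose $x\delta_r\mathcal O\subset Q^*$. If $C_2$ is large, Lemma 5 shows that $u\le l/2$ on half of $x\delta_rQ^*$.

Suppose $u\le(1+\kappa)l$ on $x\delta_r\mathcal O$. Since $x$ lies in the closure of $x\delta_rQ^+$, the rescaled Lemma 5 applied to $(1+\kappa)l-u$ gives $\frac12|Q^*|\le C(2\kappa)^{\epsilon_0}$. This is false for a small fixed $\kappa$. So some point within distance $8r$ of $x$ has $u>(1+\kappa)l$.

If $u$ exceeded a large constant at a point of $Q^-$, we could iterate this, with summable radii, inside a compact subset of $Q^*$. Then $u$ would be unbounded on that set, contradicting continuity.

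**The Hölder estimate.** Apply the Harnack inequality to $u-\inf_{\mathcal O}u$ and $\sup_{\mathcal O}u-u$, and add. This gives $\operatorname{osc}_{Q^+}u\le(1-1/C)\operatorname{osc}_{\mathcal O}u$. Since $\delta_{1/8}\mathcal O\subset Q^+$, iteration completes the proof of Theorem D. ∎

## 4. Proof of Theorem A

For $\varepsilon\in(0,1]$, append the fields $\sqrt\varepsilon\,\partial_{z_l}$ to the $V_i$, with zero matrices $\Theta$. We still write $m$ for the number of fields. All constants below are independent of $\varepsilon$.

Let $\mathcal P=\partial_t+F(t,z,U)\cdot\nabla-\frac12\sum V_i^2$. A smooth solution satisfies

$$\mathcal P|U|^2\le-\tfrac12|VU|^2+C(1+|U|^2).\tag{4.1}$$

The maximum principle gives $|U|\le C$. Similarly $\mathcal P|U-U_0|^2\le C$, so

$$|U(t,\cdot)-U_0|\le C\sqrt t.\tag{4.2}$$

The regularized system is semilinear and uniformly parabolic, with scalar principal part and lower-order terms linear in $\nabla U$. By classical theory, the bound on $|U|$ gives a solution in $C_b^\infty([0,T]\times\mathbb R^n)$. We estimate it uniformly in $\varepsilon$.

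### 4.1 Lifting

We use an explicit form of the Rothschild–Stein lifting [RS]. Let $\mathbb G$ be the free step-two group on $m$ generators. Its points are $g=(\xi,\zeta)$, with $\xi\in\mathbb R^m$ and $\zeta$ antisymmetric. With $S_{ij}=\frac12\xi_i\xi_j+\zeta_{ij}$, its horizontal fields are given by $X_l\xi_i=\delta_{il}$ and $X_lS_{ij}=\xi_i\delta_{jl}$. Define

$$\pi_z(g)=z+\sum\xi_iV_i(z)+\sum S_{ij}\,(\mathrm DV_j\,V_i)(z).$$

Taylor's formula gives

$$e_l:=V_l\circ\pi_z-X_l\pi_z=O(|\xi|^2+|\zeta|).\tag{4.3}$$

The differential of $\pi_z$ at the identity is $(\xi,\zeta)\mapsto\sum\xi_iV_i+\sum_{i<j}\zeta_{ij}[V_i,V_j]$. By (H), $\mathrm D\pi_z$ has a smooth right inverse near the identity, with uniform bounds. Let $R_l$ be this inverse applied to $e_l$. Then $(X_l+R_l)(f\circ\pi_z)=(V_lf)\circ\pi_z$ for all smooth $f$.

By (4.3), $R_l\circ\delta_r=O(r^2)$ in $C^1_{\rm loc}$. Rescaling multiplies the $\xi$-components by $1$ and the $\zeta$-components by $r^{-1}$. We thus obtain fields $X_l^r$ such that

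$$X_l^r(f\circ\pi_z\circ\delta_r)=r\,(V_lf)\circ\pi_z\circ\delta_r,\qquad X_l^r=X_l+O(r)\ \text{ in }C^1_{\rm loc}.\tag{4.4}$$

Let $d_V$ be the control distance of the $V_i$. Take a horizontal path $g(\cdot)$ of length $O(r)$ starting within $O(r)$ of the identity. Drive the fields $V_i$ by the same controls from $\pi_z(g(0))$. By (4.3) and Gronwall's lemma,

$$\text{the endpoint is within Euclidean distance }O(r^3)\text{ of }\pi_z(g(1)).\tag{4.5}$$

If $|z'-z|=r^2$ is small, then $z'=\pi_z(g)$ for some $g\in B_{Cr}$. By (4.5), a path of length $Cr$ from $z$ comes within $r^2/4$ of $z'$. Iterating,

$$d_V(z,z')\le C|z-z'|^{1/2}\qquad(|z-z'|\le1).\tag{4.6}$$

Combining (4.5) and (4.6), we have, locally uniformly in $g$ and $g'$,

$$d_V(\pi_z\delta_rg,\pi_z\delta_rg')\le r\,d_{\mathbb G}(g,g')+O(r^{3/2}).\tag{4.7}$$

### 4.2 A uniform Hölder bound

By (H), $-F=\sum c_iV_i+\sum_{i<j}c_{ij}[V_i,V_j]$ with bounded coefficients. Hence

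$$\mathcal P=\partial_t-\sum a_{ij}V_iV_j-\sum c_iV_i,$$

where $a(t,z)$ is $\frac12I$ plus a bounded antisymmetric matrix. So $a$ takes values in a fixed set $\mathcal A$. Let $\alpha_0$ be the corresponding exponent in Theorem D, and fix $0<\alpha<\min(\alpha_0,1)$. Put

$$M=\sup\frac{|U(t,z)-U(t',z')|}{(|t-t'|^{1/2}+d_V(z,z'))^\alpha}.$$

This is finite for each $\varepsilon$, because $|z-z'|\le Cd_V(z,z')$. We show that it is bounded by a blow-up argument in the manner of Simon [S].

Suppose $M_j\to\infty$ along a sequence of regularized solutions $U_j$. Choose points with $t_j'\le t_j$ at which the quotient exceeds $M_j/2$, and let $r_j=|t_j-t_j'|^{1/2}+d_V(z_j,z_j')$. Boundedness of $U_j$ gives $r_j\to0$. By (4.2), $M_jr_j^\alpha\le C(\sqrt{t_j}+r_j)$, so $t_j/r_j^2\to\infty$. Define

$$u_j(t,g)=\frac{U_j(t_j+r_j^2t,\pi_{z_j}\delta_{r_j}g)-U_j(t_j,z_j)}{M_jr_j^\alpha}.$$

By (4.7), a subsequence converges locally uniformly on $(-\infty,0]\times\mathbb G$ to a function $u$ with

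$$|u(t,g)-u(t',g')|\le(|t-t'|^{1/2}+d_{\mathbb G}(g,g'))^\alpha.\tag{4.8}$$

Apply (4.5) and (4.6) to a nearly shortest path from $z_j$ to $z_j'$. This gives $g_j\in B_2$ with $d_V(\pi_{z_j}\delta_{r_j}g_j,z_j')=O(r_j^{3/2})$. Thus $|u_j((t'_j-t_j)/r_j^2,g_j)|\ge\frac12-o(1)$, and $u$ is not constant.

For a component $U_j^l$ and either sign, let $w=\pm U_j^l-r_j|U_j|^2$. By (M) and (4.1),

$$\mathcal Pw\ge\tfrac12r_j|VU_j|^2-C|VU_j|-C\ge-C/r_j.$$

Rescale $w$ in the same way as $U_j$. The resulting functions $w_j$ converge to $\pm u^l$, and by (4.4) they satisfy

$$\partial_tw_j-\sum a_{ii'}X_i^{r_j}X_{i'}^{r_j}w_j-r_j\sum c_iX_i^{r_j}w_j\ge-Cr_j^{1-\alpha}/M_j.$$

At a local minimum of $w_j-\varphi$, the same inequality holds for $\varphi$. A strict local minimum of $\pm u^l-\varphi$ is a limit of such points, and $\mathcal A$ is compact. Therefore each $u^l$ is a solution in the sense of Theorem D on $(-\infty,0)\times\mathbb G$.

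Theorem D at scale $R$, together with (4.8), bounds the oscillation of $u^l$ on any fixed cylinder by $O(R^{\alpha-\alpha_0})$. Letting $R\to\infty$ shows that $u$ is constant, a contradiction. Hence $M\le C$. By (4.6),

$$|U(t,z)-U(t,z')|\le C|z-z'|^{\alpha/2}.\tag{4.9}$$

### 4.3 Higher derivatives

We use two inequalities for $f\in C_c^\infty(\mathbb R^n)$. The first is the subelliptic estimate

$$\|f\|_{H^{1/2}}\le C\big(\|f\|_2+\textstyle\sum\|V_if\|_2\big).\tag{4.10}$$

To see it, note that $\|f\|^2_{H^{1/2}}\le\|f\|_2^2+\sum_l\langle\partial_lf,T_lf\rangle$, where $T_l=\partial_l(1-\Delta)^{-1/2}$. By (H), $\partial_l$ is a $C_b^\infty$ combination of the $V_i$ and $[V_i,V_j]$. In the bracket terms, integrate by parts once and use that $T_l$ and $[V_i,T_l]$ are bounded on $L^2$.

The second is the Gagliardo–Nirenberg inequality [BrM]. For integers $1\le j\le s$ and $\varsigma=s+\frac12$,

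$$\|\nabla^jf\|_{L^{2\varsigma/j}}\le C\|f\|_\infty^{1-j/\varsigma}\|f\|_{H^\varsigma}^{j/\varsigma}.\tag{4.11}$$

Fix $s\ge1$ and $z_*\in\mathbb R^n$. With the weight $\varpi=\exp(-\sqrt{1+|z-z_*|^2})$, put

$$\mathcal E=\sum_{|\beta|\le s}\int\varpi|\partial^\beta U|^2,\qquad\mathcal I=\sum_{|\beta|\le s}\sum_i\int\varpi|V_i\partial^\beta U|^2.$$

Differentiate (M) and test with $\varpi\,\partial^\beta U$. The commutator

$$[\partial^\beta,V_i^2]U=V_i[\partial^\beta,V_i]U+[\partial^\beta,V_i]V_iU$$

and the term $\partial^\beta(\Theta_iV_iU)$ are bounded by $C\sum_{|\gamma|\le s}(|V_i\partial^\gamma U|+|\partial^\gamma U|)$. Integrate the term $F\cdot\nabla|\partial^\beta U|^2$ by parts. All contributions of $F$ and $G$ are then bounded by weighted integrals of products $\prod_i|\nabla^{j_i}U|$ with $1\le j_i\le s$ and $\sum j_i\le2s+1$. Young's inequality gives

$$\mathcal E'+\tfrac12\mathcal I\le C(1+\mathcal E)+C\sum_{j=1}^s\int\varpi|\nabla^jU|^{2\varsigma/j}.\tag{4.12}$$

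Tile $\mathbb R^n$ by unit cubes $Q$. Let $\chi_Q$ be translates of one cutoff, equal to $1$ near $Q$, and put $N_Q=\|\chi_QU\|_{H^\varsigma}$. By (4.10), $\sum_Q(\sup_Q\varpi)N_Q^2\le C(\mathcal E+\mathcal I)$.

Split $\chi_QU$ into its mollification at scale $\kappa$ and a remainder. The mollification has derivatives bounded by $C_\kappa$. The remainder has $H^\varsigma$ norm at most $2N_Q$ and, by (4.9), sup norm at most $C\kappa^{\alpha/2}$. So (4.11) yields

$$\int_Q|\nabla^jU|^{2\varsigma/j}\le C_\kappa+o(1)N_Q^2\qquad(\kappa\to0).$$

For a small fixed $\kappa$, the multiple of $\mathcal I$ arising from the last term of (4.12) is absorbed on the left. We get $\mathcal E'\le C(1+\mathcal E)$.

This bound is uniform in $z_*$ and $\varepsilon$, for every $s$. Sobolev embedding and the equation now bound all derivatives of $U$. Letting $\varepsilon\to0$ along a subsequence gives a $C_b^\infty$ solution of (M).

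### 4.4 Uniqueness

The difference $\Delta$ of two Lipschitz solutions satisfies

$$\partial_t\Delta+F\cdot\nabla\Delta=\tfrac12\textstyle\sum V_i^2\Delta+\sum\Theta_iV_i\Delta+O(|\Delta|),$$

with a Lipschitz drift. Testing with $\varpi\Delta$ gives $\frac d{dt}\int\varpi|\Delta|^2\le C\int\varpi|\Delta|^2$, so $\Delta=0$. This argument does not use (H).

Solving the Lipschitz SDE with feedback $U$ and applying Itô's formula produces an equilibrium adapted to $W$. For any equilibrium, put $\bar Y=Y-U(T-t,Z)$ and $\bar K^i=K^i-V_iU(T-t,Z)$. Itô's formula gives

$$d\bar Y=O(|\bar Y|+|\bar K|)\,dt+\textstyle\sum\bar K^idW^i+dM,\qquad\bar Y_T=0.$$

Hence $\mathbb E|\bar Y_t|^2+\frac12\mathbb E\int_t^T|\bar K|^2\le C\int_t^T\mathbb E|\bar Y|^2$. So $\bar Y=0$, $\bar K=0$, and $Z$ solves the same Lipschitz SDE. ∎

## 5. Proof of Theorem B

Put

$$\mathcal H(v)=\partial_tv+b\cdot\nabla v+\tfrac12|\nabla_xv|^2-\tfrac12\textstyle\sum V_i^2v.$$

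Differentiating $\mathcal H(v)=f$ shows that $U=\nabla v$ solves (M) with the coefficients (1.1). We construct $v$ so that $\mathcal H(v)$ is smooth while $\nabla v$ jumps at the single point $P=(T,z_0)$. It is a viscous shock layer, expanded to all orders in the spirit of [GX], whose width vanishes at $P$.

We work near $P$ in $\{t\le T\}$ and let $\rho$ be the Euclidean distance to $P$. Say $V_1(z_0)\ne0$.

### 5.1 The phase

Choose $\ell\perp\mathcal V(z_0)$ with $|\Pi\ell|=1$. The matrix $S_{ij}=\ell\cdot(\mathrm DV_j\,V_i)(z_0)$ is symmetric, because $\ell$ annihilates the brackets. Also $\sum_ic_iS_{ij}=0$ whenever $\sum c_iV_i(z_0)=0$. Hence there is a quadratic polynomial $\phi_0$ that satisfies, at $z_0$,

$$\phi_0=0,\qquad\nabla\phi_0=\ell,\qquad\mathrm D^2\phi_0(V_i,V_j)=-S_{ij}.$$

Then $V_i\phi_0=V_iV_j\phi_0=0$ at $z_0$.

Take coordinates $(\xi,y)$ centered at $z_0$ in which $V_1=\partial_\xi$. Let $q=|z-z_0|^2-V_1\phi_0$, and set

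$$\phi=\phi_0+(T-t)\xi+\int_0^\xi q(\xi',y)\,d\xi'.$$

At $z_0$ we have $q=0$ and $V_jq=0$ for all $j$. In particular the integral equals $\xi q+O(|z-z_0|^3)$. It follows that

$$\phi=V_i\phi=V_iV_j\phi=0\ \text{ and }\ \nabla\phi=\ell\ \text{ at }P,\qquad V_1\phi=T-t+|z-z_0|^2.\tag{5.1}$$

Since $\nabla_x\phi\ne0$ near $P$, integrating along this field gives a smooth $\psi$ such that

$$\mathcal D\phi=0,\qquad\text{where }\ \mathcal D=X_0-\tfrac12\textstyle\sum V_i^2,\quad X_0=\partial_t+b\cdot\nabla+\nabla_x\psi\cdot\nabla_x.$$

Now $\mathcal H(\psi+\omega)$ equals a fixed smooth function plus

$$\mathcal N(\omega)=\mathcal D\omega+\tfrac12|\nabla_x\omega|^2-\tfrac12|\nabla_x\phi|^2.$$

We will make $\mathcal N(\omega)$ vanish to infinite order at $P$.

### 5.2 A symbol calculus

Put

$$\kappa=|\nabla_x\phi|^{-2},\quad w=\kappa\textstyle\sum(V_i\phi)^2,\quad h=\sqrt w,\quad n_i=V_i\phi/h,\quad s=\phi/w.$$

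By (5.1), $c\rho^2\le h\le C\rho$. Also $\sum n_i^2=|\nabla_x\phi|^2$.

Let $\mathcal R$ be the algebra generated by $h$, the $n_i$ and the smooth functions. Let $\mathcal R_k$ be its ideal generated by the products $h^af_1\cdots f_j$, where the $f_i$ are smooth and vanish at $P$, and $2a+j\ge k$. Elements of $\mathcal R_k$ are $O(\rho^{k/2})$.

For any smooth space-time vector field $X$,

$$Xh=\frac{X\kappa}{2\kappa}h+\kappa\sum n_i\,XV_i\phi,\qquad hXn_i=XV_i\phi-n_iXh.$$

Both expressions lie in $\mathcal R$. By (5.1), they lie in $\mathcal R_1$ when $X=V_j$. Checking on generators gives

$$hX\,\mathcal R_k\subset\mathcal R_k,\qquad hV_j\,\mathcal R_k\subset\mathcal R_{k+1}.\tag{5.2}$$

Let $\mathcal S_k$ consist of the finite sums of terms $r\gamma(s)$, with $r\in\mathcal R_k$ and $\gamma$ a Schwartz function. We have

$$wXs=X\phi-2s\,hXh,\qquad hV_js=n_j-2s\,V_jh.\tag{5.3}$$

So $wX$ preserves $\mathcal S_k$. Consequently, derivatives of order $j$ of elements of $\mathcal S_k$ are $O(\rho^{k/2-4j})$.

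For $r\in\mathcal R_k$ and $\gamma$ Schwartz, (5.2) and (5.3) give

$$X(wr\gamma)\in r\gamma'X\phi+\mathcal S_{k+1},\qquad V_j(wr\gamma)\in h\,(rn_j\gamma'+\mathcal S_{k+1}),\qquad V_j^2(wr\gamma)\in rn_j^2\gamma''+\mathcal S_{k+1}.$$

Since $X_0\phi=\frac12\sum V_i^2\phi\in\mathcal R_1$, we conclude that

$$\mathcal D(wr\gamma)\in-\tfrac12|\nabla_x\phi|^2r\gamma''+\mathcal S_{k+1}.\tag{5.4}$$

### 5.3 The expansion

Let $\Gamma(s)=-\log(2\cosh s)$. Then $\Gamma'=-\tanh$ and $\Gamma''=\Gamma'^2-1$. Both $\Gamma''$ and $\gamma_0=\Gamma-s\Gamma'$ are Schwartz functions. For $\omega_0=w\Gamma(s)$,

$$\nabla\omega_0=\Gamma'\nabla\phi+\gamma_0\nabla w,\qquad\mathcal D\omega_0=\gamma_0\,\mathcal Dw-\tfrac12\Gamma''\textstyle\sum_j(n_j-2sV_jh)^2.$$

By (5.2), $\nabla w$ and $\mathcal Dw$ lie in $\mathcal R_2$. The equation for $\Gamma$ therefore gives $\mathcal N(\omega_0)\in\mathcal S_1$.

Suppose we have found $\omega_j\in w\mathcal S_j$ for $1\le j<k$ such that

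$$\mathcal N(\omega_0+\dots+\omega_{k-1})=\tfrac12|\nabla_x\phi|^2\textstyle\sum_\nu r_\nu g_\nu(s),$$

a finite sum with $r_\nu\in\mathcal R_k$ and $g_\nu$ Schwartz. By (5.4), adding $\omega_k=w\sum r_\nu\gamma_\nu(s)$ changes $\mathcal N$ by

$$-\tfrac12|\nabla_x\phi|^2\textstyle\sum_\nu r_\nu\,(\gamma_\nu''+2\tanh(s)\gamma_\nu')\quad\text{modulo }\mathcal S_{k+1}.$$

For each Schwartz function $g$, the equation $\gamma''+2\tanh(s)\gamma'=g$ has a Schwartz solution. Indeed,

$$\gamma'(s)=\cosh^{-2}(s)\Big(c+\int_0^s\cosh^2(s')g(s')\,ds'\Big)$$

is Schwartz for every $c$. We choose $c$ so that $\int\gamma'=0$, and integrate from $-\infty$. The induction thus continues, with $\mathcal N(\omega_0+\dots+\omega_k)\in\mathcal S_{k+1}$.

We sum the series by Borel's method. Fix a smooth cutoff $\chi$ equal to $1$ near $0$. Derivatives of order $j$ of $\chi(\rho/\epsilon)\omega_k$ are $O(\rho^{k/2-4j})$, uniformly in $\epsilon$. So we can choose $\epsilon_k\downarrow0$ such that all derivatives of order at most $k/16$ of $\chi(\rho/\epsilon_k)\omega_k$ are bounded by $2^{-k}\rho^{k/8}$. Set

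$$\omega=\omega_0+\sum_{k\ge1}\chi(\rho/\epsilon_k)\omega_k.$$

The sum is locally finite off $P$. Near $P$, the derivatives of $\omega-\sum_{k<N}\omega_k$ up to order $N/16$ are $O(\rho^{N/8})$. As $N$ is arbitrary, every derivative of $\mathcal N(\omega)$ vanishes to infinite order at $P$. Moreover,

$$\nabla\omega=-\tanh(s)\nabla\phi+o(1)\qquad(\rho\to0).\tag{5.5}$$

Let $v$ be $\psi+\omega$ multiplied by a smooth cutoff equal to $1$ near $P$, with small support in $\{t>0\}$. Then $v(0,\cdot)=0$, and $f:=\mathcal H(v)$ extends to a function in $C_c^\infty([0,T]\times\mathbb R^n)$. The function $U=\nabla v$ is bounded, is smooth off $P$, and solves (M) there.

### 5.4 Blow-up

At the points $(T,z_0\pm\epsilon\Pi\ell)$ we have $\phi\sim\pm\epsilon$ and $w=O(\epsilon^2)$, so $s\to\pm\infty$. By (5.5), $U$ has the two different limits $\nabla\psi(P)\mp\ell$ along these points. A Lipschitz solution on $[0,T]$ would agree with $U$ for $t<T$, by §4.4, and hence everywhere off $P$. So none exists.

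### 5.5 Two equilibria

Consider

$$dZ_t=-\big(b(Z_t)+\Pi U(T-t,Z_t)\big)dt+\textstyle\sum V_i(Z_t)\circ dW_t^i,\qquad Z_0=z_0.\tag{5.6}$$

Let $Z^\epsilon$ solve this equation with $U$ replaced, for $t\le\epsilon$, by the constant $\nabla\psi(P)-\ell$. Extend $\phi$ to a $C_b^\infty$ function. Put $\Phi_t=\phi(T-t,Z_t^\epsilon)$, and let $\mathcal M$ be its martingale part.

The drifts are uniformly bounded. Using (5.1), Itô's formula and Doob's inequality give successively

$$\mathbb E\sup_{t'\le t}|Z_{t'}^\epsilon-z_0|^2\le Ct,\qquad\mathbb E\sup_{t'\le t}|V\phi(T-t',Z^\epsilon_{t'})|^2\le Ct^2,\qquad\mathbb E\sup_{t'\le t}|\mathcal M_{t'}|^2\le Ct^3.$$

Apply Chebyshev's inequality at dyadic times and sum. For small $t_0$, independent of $\epsilon$, the following holds with probability at least $\frac34$:

$$|Z^\epsilon_t-z_0|\le t^{1/4},\qquad w(T-t,Z_t^\epsilon)\le t^{3/2},\qquad|\mathcal M_t|\le t^{5/4}\qquad\text{for all }t\le t_0.$$

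Work on this event. Since $\mathcal D\phi=0$, the drift of $\Phi$ is $(\nabla_x\psi-\Pi U)\cdot\nabla_x\phi$, with $U$ replaced as above for $t\le\epsilon$. For small $t_0$, this drift is at least $\frac34$ when $t\le\epsilon$.

For $t>\epsilon$, as long as $\Phi_t\ge t/2$ we have $s\ge t^{-1/2}/2$. By (5.5), the drift is then again at least $\frac34$, so $\Phi_t\ge\frac34t-t^{5/4}>t/2$. By continuity, $\Phi_{t_0}\ge t_0/2$.

The laws of $(Z^\epsilon,W)$ are tight. The drift in (5.6) is bounded, and it is continuous for $t>0$. Hence any limit as $\epsilon\to0$ is a weak solution of (5.6), and it satisfies $\mathbb P(\Phi_{t_0}\ge t_0/2)\ge\frac34$. Starting instead with the constant $\nabla\psi(P)+\ell$ gives a weak solution with $\mathbb P(\Phi_{t_0}\le-t_0/2)\ge\frac34$. These two laws differ.

For either solution, put $Y_t=U(T-t,Z_t)$ and $K^i_t=V_iU(T-t,Z_t)$ for $t>0$. By Itô's formula they satisfy (E) on $(0,T]$ with $M=0$. Since $Y$ is bounded, Itô's formula for $|Y|^2$ gives $\mathbb E\int_0^T|K|^2<\infty$. Hence $Y_0:=Y_{0+}$ exists, and (E) holds on $[0,T]$ for the usual augmentation of the filtration. ∎

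## References

- [AGT] F. Abedin, C. Gutiérrez, G. Tralli, *Harnack's inequality for a class of non-divergent equations in the Heisenberg group*, arXiv:1705.10856.
- [BCCD] E. Bayraktar, A. Cecchin, A. Cohen, F. Delarue, *Finite state mean field games with Wright–Fisher common noise*, J. Math. Pures Appl. 147 (2021).
- [BM] C. Bertucci, C. Meynard, *Noise through an additional variable for mean field games master equation on finite state space*, arXiv:2402.05635.
- [BrM] H. Brezis, P. Mironescu, *Gagliardo–Nirenberg, composition and products in fractional Sobolev spaces*, J. Evol. Equ. 1 (2001).
- [CGM] C. Collot, T.-E. Ghoul, N. Masmoudi, *Singularity formation for Burgers equation with transverse viscosity*, Ann. Sci. Éc. Norm. Supér. 55 (2022).
- [D1] F. Delarue, *On the existence and uniqueness of solutions to FBSDEs in a non-degenerate case*, Stochastic Process. Appl. 99 (2002).
- [D2] F. Delarue, *Restoring uniqueness to mean-field games by randomizing the equilibria*, arXiv:1804.03561.
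- [DMMPR] G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti, F. Rindler, *On the converse of Pansu's theorem*, arXiv:2211.06081.
- [DR] G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).
- [F] R. Foguen Tchuendom, *Uniqueness for linear-quadratic mean field games with common noise*, Dyn. Games Appl. 8 (2018).
- [G] A. Goffi, *Interior a priori estimates for supersolutions of fully nonlinear subelliptic equations under geometric conditions*, arXiv:2305.17122.
- [GT] C. Gutiérrez, F. Tournier, *Harnack inequality for a degenerate elliptic equation*, Comm. Partial Differential Equations 36 (2011).
- [GX] J. Goodman, Z. Xin, *Viscous limits for piecewise smooth solutions to systems of conservation laws*, Arch. Rational Mech. Anal. 121 (1992).
- [H] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967).
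- [HW] X. Huang, F.-Y. Wang, *Degenerate SDEs with singular drift and applications to Heisenberg groups*, arXiv:1710.01043.
- [HZ] Z. Hao, X. Zhang, *Harnack estimates for nondivergence kinetic equations*, arXiv:2609.15534.
- [KNS] A. Kiselev, F. Nazarov, R. Shterenberg, *Blow up and regularity for fractal Burgers equation*, Dyn. Partial Differ. Equ. 5 (2008).
- [KS] N. Krylov, M. Safonov, *A certain property of solutions of parabolic equations with measurable coefficients*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
- [L+] A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, *An Aleksandrov estimate for kinetic equations with rough coefficients*, arXiv:2610.13921.
- [MPY] J. Ma, P. Protter, J. Yong, *Solving forward-backward stochastic differential equations explicitly: a four step scheme*, Probab. Theory Related Fields 98 (1994).
- [RS] L. Rothschild, E. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976).
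- [S] L. Simon, *Schauder estimates by scaling*, Calc. Var. Partial Differential Equations 5 (1997).
- [T] G. Tralli, *A certain critical density property for invariant Harnack inequalities in H-type groups*, arXiv:1302.4999.
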